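\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\N}{{\rm N}}\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}\newcommand{\m}{\mathfrak m}\newcommand{\f}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}\newcommand{\fd}{\mathfrak d}\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}\newcommand{\M}{\mathfrak M}\newcommand{\B}{\mathbb B}
\newcommand{\Cor}{{\rm Cor}}

\title{Freeness and homotopy invariance\\ for the motivic complexes of $\Qb(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
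\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

{\bf 1. Polylogarithmic complexes}. All groups in this introduction are tensored with $\Q$. Goncharov [G1] attached to a field $F$ the complex $\Gamma(F;n)$:
$${\cal B}_n\to{\cal B}_{n-1}\otimes F^*\to\dots\to{\cal B}_2\otimes\Lambda^{n-2}F^*\to\Lambda^nF^*,$$
where ${\cal B}_m$ is generated by classical $m$-logarithms. Its regulator map is written down in [G3]. That paper depends on two conjectures. The first says that $H^i\Gamma(F;n)={\rm gr}^\gamma_nK_{2n-i}(F)$. The second is {\it homotopy invariance} ([G1], conjecture 1.39), which describes $\Gamma(F(t);n)$ by residues.

{\bf 2. The freeness conjecture}. The shape of the complex has a Lie-theoretic explanation. Let ${\cal L}(F)$ be the Lie coalgebra of mixed Tate motives over $F$. Let $\g_F$ be the dual pro-nilpotent Lie algebra, and $I_F$ its ideal of elements of weight $\geq2$. The freeness conjecture ([G2], conjecture 1.20) has two parts:

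(a) $I_F$ is a free Lie algebra;

(b) its generators are dual to the groups ${\cal B}_n(F)$.

The actual dual of the space of generators of weight $n\geq2$ is
$$\B_n(F):=H^1(I_F)_n={\rm Ker}\bigl({\cal L}_n(F)\to\Lambda^2({\cal L}(F)/{\cal L}_1(F))\bigr).$$
It contains the motivic $n$-logarithms. The cobracket defines a complex, in degrees $[1,n]$,
$$\Gamma^\natural(F;n):\qquad\B_n\to\B_{n-1}\otimes F^*\to\dots\to\B_2\otimes\Lambda^{n-2}F^*\to\Lambda^nF^*.$$
Part (b) would identify it with $\Gamma(F;n)$.

For a number field, (a) is automatic because $\g_F$ itself is free. For $F=\Qb(t)$ mixed Tate motives still exist unconditionally, but $\g_F$ has infinitely many relations in every weight $\geq2$. We prove (a) for this field.

\begin{theorem}\label{A}
The Lie algebra $I_{\Qb(t)}$ is free.
\end{theorem}

\begin{theorem}\label{B}
For all $n\geq2$ and all $i$ there is a canonical isomorphism
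$$H^i\Gamma^\natural(\Qb(t);n)={\rm gr}^\gamma_nK_{2n-i}(\Qb(t)).$$
Moreover, the residues give a quasi-isomorphism
$$\Gamma^\natural(\Qb(t);n)/\Gamma^\natural(\Qb;n)\longrightarrow\bigoplus_{a\in\Qb}\Gamma^\natural(\Qb;n-1)[-1].$$
\end{theorem}

{\bf 3. Comparison with earlier work}. Goncharov and Rudenko [GR] studied the freeness conjecture in weight four. Charlton, Gangl, Radchenko and Rudenko [CGRR] proved the surjectivity part of the related depth conjecture over quadratically closed fields. Their argument extracts roots, which $\Qb(t)$ lacks. In arbitrary weight, Rudenko [R] proved homotopy invariance in the degree next to the Milnor degree. Kupers, Rudenko and Sierra [KRS] gave a presentation of ${\cal L}(F)$ for number fields. None of these results is used below. As far as I know, theorem \ref{B} is the first case of a function field of characteristic zero whose $K$-theory is computed in all weights by complexes of this shape.

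{\bf 4. Remarks}. Part (b) is not proved here. So the two conjectures of s.~1.1 are established with $\B_n$ in place of ${\cal B}_n$, and their original form remains open. The proof also needs the constants to be algebraic numbers.

A relation in $I_{\Qb(t)}$ produces an identity between the valuations of the numbers $\xi-a$ and real periods, valid for all $\xi$ in a number field. We extract from it an identity in which the primes dividing $\xi-a$, $a\neq0$, occur one at a time. The circle method then shows that this identity is trivial. The last step is modelled on the characterizations of the logarithm among additive functions by Erd\H os [Er], Wirsing [W] and Elliott [El]. It uses Vinogradov's bilinear sums, and an induction on the largest prime as in Tate's computation of $K_2(\Q)$.

\section{The main result}

{\bf 1. The Lie algebra of a number field}. Let $K$ be a totally imaginary number field, and $V=K^*\otimes\Q={\cal L}_1(K)$. Choose an embedding $\sigma$ for each infinite place, and single out one of them, $\sigma_0$.

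The Lie algebra $\g_K$ is free, with generators dual to the groups $K_{2m-1}(K)_\Q$ (see [DG]). By the theorems of Dirichlet and Borel [Bo], the following functionals $\tau$ on ${\cal L}(K)$ are free topological generators over $\R$:

i) in weight one, the valuations $v_\p$ and the functionals $\log|\sigma(\cdot)|$ with $\sigma\neq\sigma_0$;

ii) in weight $m\geq2$, the real Lie periods $\tau_{\sigma,m}$ at all $\sigma$.

Up to a nonzero constant, $\tau_{\sigma,m}({\rm Li}_m(x))={\cal P}_m(\sigma x)$, see [BD]. Here ${\cal P}_m(z)$ is the real part ($m$ odd) or the imaginary part ($m$ even) of
$$\sum_{k<m}\frac{2^kB_k}{k!}{\rm Li}_{m-k}(z)\log^k|z|.$$
The functionals i) are coordinates on $V_\R$. We write $w_\p$, $w_\sigma$ for the coordinates of a vector $w$.

{\bf 2. The punctured line}. Let $S\subset K$ be a finite set with $0\in S$ and $S':=S\setminus\{0\}$ nonempty. Let $\n_S$ be the free Lie algebra on weight one generators $e_a$, $a\in S$. By [EL] and [DG], the Lie algebra of mixed Tate motives over ${\mathbb A}^1_K\setminus S$ is $\n_S\rtimes\g_K$. The inverse limit over $K$ and $S$ is $\g_{\Qb(t)}$.

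We take a tangential base point at infinity. The action is then given by motivic correlators ([G4], [GR]):
$$\tau(e_a)=[e_a,A^\tau_a],\qquad A^\tau_a=\sum_{a_i\in S}\tau\bigl(\Cor(a,a_1,\dots,a_m)\bigr)e_{a_1}\cdots e_{a_m},$$
where $m$ is the weight of $\tau$. We need the following properties of correlators. First, $\Cor(a,b)$ is the class $[a-b]\in V$ for $a\neq b$. Second, for $m\geq2$ and $b,\xi\neq0$,
$$\Cor(b,0,\dots,0,\xi)=\pm{\rm Li}_m(\xi/b),\qquad\Cor(0,\dots,0,\xi)=0.$$
Third, $\tau_{\sigma,m}(\Cor(a,a_1,\dots,a_{m-1},\xi))$ is the value at $\sigma\xi$ of a smooth function on $\mathbb C\setminus\sigma S$.

{\bf 3. Main result: the precise form}. Put $\n'_S=[\n_S,\n_S]$ and ${\cal A}_S=\n'_S/[\n'_S,\n'_S]$.

\begin{theorem}\label{main}
Every class in $H^1(I_K,{\cal A}_S^\vee)$ becomes zero after finitely many points of $K$ are added to $S$.
\end{theorem}

Introduce variables $s_a$, $a\in S$. For $\xi\in K\setminus S$, $b\in S'$ and a generator $\tau$ of weight $m$, put
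$$w(\xi)=\sum_{a\in S}s_a[\xi-a],$$
$$\nu_{\tau,b}(\xi)=\sum_{a_i\in S}\tau\bigl(\Cor(b,a_1,\dots,a_{m-1},\xi)-\Cor(0,a_1,\dots,a_{m-1},\xi)\bigr)s_{a_1}\cdots s_{a_{m-1}}.$$
In weight one, $\nu_{\tau,b}(\xi)=\tau(1-b/\xi)$. A polynomial on an infinite-dimensional space means a polynomial function, so it may have infinitely many monomials.

\begin{proposition}\label{key}
Put $s_0=1$ and $s=(s_b)_{b\in S'}$. Let $D_{\tau,b}(s;w)$ be real polynomials of bounded degree in $s$ and $w\in V_\R$. Suppose that
\begin{equation}\label{id}
\sum_\tau\sum_{b\in S'}D_{\tau,b}(s;w(\xi))\,\nu_{\tau,b}(\xi)=0\qquad\mbox{for all }\xi\in K\setminus S.
\end{equation}
Then all $D_{\tau,b}$ vanish.
\end{proposition}

{\bf Deduction of theorem \ref{main}}. Let $\varphi$ be a real functional on the weight $n$ part of $H^1(I_K,{\cal A}^\vee_S)$. Assume that for each $\xi$ it factors through $H^1(I_K,{\cal A}^\vee_{S\cup\xi})$. It suffices to show that $\varphi=0$.

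By Shapiro's lemma, $H^1(I_K,{\cal A}_S^\vee)=H^1(\g_K,{\cal A}_S^\vee\otimes{\rm Sym}\,V)$. Since $\g_K$ is free, $\varphi$ is a family of polynomial maps $C_\tau:V_\R\to{\cal A}_S\otimes\R$, homogeneous for the total weight, such that
\begin{equation}\label{cyc}
\sum_\tau\bigl(\tau+\tau(w)\bigr)C_\tau(w)=0.
\end{equation}
Here $\tau(w)=0$ if $\tau$ has weight $>1$. By assumption, this family lifts to a solution of (\ref{cyc}) with values in ${\cal A}_{S\cup\xi}\otimes\R$.

Write $u\in\n_S$ as $\sum u_ae_a$ in the enveloping algebra. Let $\partial_au$ be the image of $u_a$ under $e_b\mapsto s_b$. The Magnus map $(\partial_a)_{a\in S}$ is injective on ${\cal A}_S$, and $\sum s_a\partial_a=0$ there. For $u\in\n_{S\cup\xi}$, the chain rule gives, at $s_\xi=0$,
$$\partial_\xi(\tau u)=\sum_{a\in S}s_a\,\partial_au\cdot\partial_\xi A^\tau_a-\tau(w(\xi))\,\partial_\xi u.$$
Apply $\partial_\xi$ to the lifted equation (\ref{cyc}), and put $s_\xi=0$, $w=w(\xi)$. The terms containing $\partial_\xi C_\tau$ cancel. After eliminating $s_0\partial_0C_\tau$ we obtain (\ref{id}) with $D_{\tau,b}=s_b\partial_bC_\tau$. Proposition \ref{key} and homogeneity give $C_\tau=0$. \qed

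{\bf 4. A theorem on additive functions}. Here is the arithmetic input. Let $T$ be a finite set of primes of $K$. We assume that it contains the primes of norm $\leq|S|$, and those at which some nonzero difference of elements of $S$ is not a unit. A {\it sector} is a nonempty open subset of $\prod_{v\in T}(K_v\setminus S)$ on which all $v(\xi-a)$, $a\in S$, are constant.

For $\q\notin T$ put $v^\pm_\q(\xi)=\max(\pm v_\q(\xi),0)$. Let $K_\infty=K\otimes\R$. Fix a finite-dimensional space ${\cal E}$ of smooth real functions on $\{z\in K_\infty:z_\sigma\notin\sigma S\mbox{ for all }\sigma\}$.

Consider ${\cal E}$-valued polynomials $G$ of degree $\leq n$ in the variables $v^\pm_\q$, $\q\notin T$. Write $G(\xi)$ for the value at $z=\xi$ of the function $G(v^+(\xi),v^-(\xi))$. Given $\xi_0\in K\setminus S$ and a prime $\fl\notin T$, put
$$G^\flat(z)=G\bigl(v^+(\xi_0)+\lambda(z)e_\fl,\;v^-(\xi_0)\bigr)(z),\qquad\lambda(z)=\frac{\log\N(z/\xi_0)}{\log\N\fl}.$$
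Here $\N$ is the norm and $e_\fl$ is the coordinate vector. The shift by $\lambda$ restores the product formula.

\begin{theorem}\label{add}
Let $G_0$ and $G_{b,\p,k}$, for $b\in S'$, $\p\notin T$, $k\geq1$, be such polynomials. Suppose that for every $\xi\in K$ in a given sector
\begin{equation}\label{addid}
G_0(\xi)+\sum_{b\in S'}\ \sum_{\p\notin T,\ v_\p(\xi-b)>0}G_{b,\p,v_\p(\xi-b)}(\xi)=0.
\end{equation}
Let $\xi_0\in K$ lie in the sector, and let $\fl,\p_*\notin T$ be distinct primes at which $\xi_0$ is a unit. Assume that $G_{b,\p_*,1}=0$ for all $b$. Then $G_0^\flat=0$, and $G^\flat_{b,\p,k}=0$ whenever $\p\neq\fl$ and $v_\p(\xi_0)=0$.
\end{theorem}

No growth condition is imposed on the coefficients. Proposition \ref{key} and theorem \ref{add} are proved in section 4.

\section{The motivic complexes of $\Qb(t)$}

Put $k=\Qb$ and $F=k(t)$.

{\bf 1. Proof of theorem \ref{A}}. The part of weight $\geq2$ of $\n_S\rtimes\g_K$ is $\n'_S\rtimes I_K$. Both factors are free, by the Shirshov--Witt theorem. The Hochschild--Serre spectral sequence therefore gives
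$$H^2(I_F)=\varinjlim_{K,S}H^1(I_K,{\cal A}_S^\vee).$$
This is zero by theorem \ref{main}. A graded pro-nilpotent Lie algebra with $H^2=0$ is free. \qed

{\bf 2. Proof of theorem \ref{B}}. The complex $\Gamma^\natural(F;n)$ is a subcomplex of the weight $n$ part of the cochain complex $\Lambda^\bullet{\cal L}(F)$. Following Goncharov, filter both by the number of factors from ${\cal L}_1$. The graded pieces of the larger complex compute $H^*(I_F)\otimes\Lambda^j{\cal L}_1$. By theorem \ref{A} these groups are the graded pieces of the smaller one. Hence $H^i\Gamma^\natural(F;n)=H^i(\g_F)_n$. The same holds for $k$.

The natural map from $H^*(\g_F)$ to the motivic cohomology of $F$ is multiplicative. The corresponding map for $k$ is an isomorphism [DG]. Both sides for $F$ are free modules over $H^*(\g_k)$, with basis $1$ and the classes $t-a$, $a\in k$. For $H^*(\g_F)$ this follows from the Hochschild--Serre spectral sequence, and for motivic cohomology from localization. This proves the first statement.

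The centralizer of $e_a$ in $\g_F$ is $\Q e_a\times\g_k$. The residue at $a$ restricts a cochain to this subalgebra and takes the coefficient of the dual of $e_a$. It preserves the subcomplexes $\Gamma^\natural$, since a map of graded Lie coalgebras preserves the spaces $\B_m$. It is $H^*(\g_k)$-linear, kills $1$, and sends $t-b$ to $\delta_{ab}$. The second statement follows. \qed

{\bf 3. Example}. Take any $x\in\B_i(F)$ and $y\in\B_j(F)$, for instance ${\rm Li}_i(f)$ and ${\rm Li}_j(g)$ with $f,g\in F$. By theorem \ref{A}, some element of ${\cal L}_{i+j}(F)$ has cobracket $x\wedge y$ modulo terms with a factor of weight one. No extension of $F$ is needed.

\section{Proofs}

{\bf 1. Independence of polylogarithms}.

\begin{lemma}\label{ind}
Let $b$ run through a finite subset of $\mathbb C^*$. The functions $1$, $\log|z-b|$ and ${\cal P}_j(z/b)$, $j\geq2$, are linearly independent over $\R[\log|z|]$.
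\end{lemma}

{\bf Proof}. Continue a relation analytically, with $z$ and $\bar z$ independent. Take its variation as $z$ goes around $b$. The variation of ${\rm Li}_i(z/b)$ is a nonzero multiple of $\log^{i-1}(z/b)$. So we get a polynomial relation between $\log(z/b)$ and $\log|z|$, which are algebraically independent. Its top term in $\log(z/b)$ shows that the coefficient of the function of highest weight attached to $b$ is zero. \qed

{\bf 2. Proof of proposition \ref{key}}. We assume theorem \ref{add}. Fix a sector. On it $w_v(\xi)$ and $\nu_{v,b}(\xi)$ are independent of $\xi$ for $v\in T$. Substitute these values into all the polynomials. Put
$$D_T=\sum_{v\in T,\ b\in S'}\nu_{v,b}D_{v,b},\qquad D_\q=\sum_{b\in S'}D_{\q,b}.$$
A prime $\p\notin T$ enters (\ref{id}) in one of three ways:

a) $v^+_\p(\xi)>0$. Then $w_\p=v^+_\p$ and $\nu_{\p,b}=-v^+_\p$ for all $b$.

b) $v^-_\p(\xi)>0$. Then $w_\p=-(1+\sum s_b)v^-_\p$ and $\nu_{\p,b}=0$.

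c) $v_\p(\xi-b)=k>0$ for one $b\in S'$. Then $w_\p=ks_b$ and $\nu_{\p,b'}=k\delta_{bb'}$.

We claim that, after the substitution, all the following polynomials vanish:

i) $D_T$, and $D_{\tau,b}$ for $\tau$ attached to an infinite place;

ii) $D_{\p,b}$ for $\p\notin T$;

iii) $\Delta_\p D_\q:=D_\q-D_\q|_{w_\p=0}$ for distinct $\p,\q\notin T$.

Grade those in i) by the degree in $s$, and those in ii), iii) by the degree in $(s,w_\p)$. Suppose the claim is false. Let $m$ be the least degree that occurs, and write $[\,\cdot\,]$ for the part of degree $m$.

Take the part of (\ref{id}) of degree $m$ in $s$. A term involving two different primes of type c) has degree $>m$. Indeed, it comes from a polynomial in the list, and a further variable $w_\p=ks_b$ raises the degree. We therefore get an identity of the form (\ref{addid}), with values in polynomials in $s$. In it
$$G_{b,\p,k}=k[D_{\p,b}]-\sum_{\q\neq\p}v^+_\q[\Delta_\p D_\q]\qquad\mbox{at }w_\p=ks_b,$$
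$$G_0=[D_T]+\sum_{\tau\ \rm infinite}\ \sum_b[D_{\tau,b}]\cdot\nu_{\tau,b}|_{s=0}+G'.$$
The remaining variables are evaluated at $w_\q=v^+_\q-v^-_\q$ and $w_\sigma=\log|z_\sigma|$. The term $G'$ comes from the primes of type a). It vanishes when $v^+=0$. Neither $G'$ nor $G_{b,\p,k}$ involves $z_{\sigma_0}$.

Choose $\xi_0,\fl,\p_*$ as in theorem \ref{add}, and put $\Theta_b=G_{b,\p_*,1}/\log\N\p_*$. On the sector, the product formula reads
$$\sum_{\p\notin T}\max(v_\p(\xi-b),0)\log\N\p=\log\N(\xi-b)+\sum_{\q\notin T}v^-_\q(\xi)\log\N\q+{\rm const}.$$
So we may subtract $k\log\N\p\cdot\Theta_b$ from $G_{b,\p,k}$, and add $\Theta_b$ times the right side to $G_0$. Theorem \ref{add}, applied to each coefficient in $s$, now gives
$$G^\flat_{b,\p,k}=k\log\N\p\cdot\Theta^\flat_b,\qquad G_0^\flat+\sum_b\Theta_b^\flat\cdot(\log\N(z-b)+c_b)=0$$
with constants $c_b$.

Apply lemma \ref{ind} to the second relation, in the variable $z_{\sigma_0}$. It shows that $\Theta_b^\flat=0$, and that the coefficients of the polylogarithms at $\sigma_0$ vanish. The resulting identities involve $z_{\sigma_0}$ only through $\lambda$, so we may put $\lambda=0$. Thus $G_0$, and $G_{b,\p,k}$ for $v_\p(\xi_0)=0$, vanish at $(v^+(\xi_0),v^-(\xi_0))$ for every $\xi_0$ in the sector.

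By strong approximation, the sector contains $\xi_0$ with $v^+(\xi_0)=0$ which is a unit at any given finite set of primes outside $T$. We can multiply it by powers of generators of prime powers, chosen close to $1$ at $T$. So the possible vectors $v^-(\xi_0)$ are Zariski dense among those vanishing at the given primes.

Take $v^+=0$. Lemma \ref{ind}, applied at each infinite place, gives $[D_T]=[D_{\tau,b}]=0$. Varying $k$ gives $[D_{\p,b}]=0$. Next take $v^+$ supported at a single prime $\q$. This gives $[\Delta_\p D_\q]=0$. We have contradicted the choice of $m$, and the claim follows.

Now vary the sector. When all $v(\xi)$, $v\in T$, are very negative, $w_v=(1+\sum s_b)v(\xi)$. These values are Zariski dense. Hence $D_{\tau,b}=0$ unless $\tau\in T$.

Finally, fix $v\in T$ and suppose that some $D_{v,b}$ is nonzero. Choose $b$ for which its degree $e$ in $w_v$ is largest. Take sectors with $v(\xi-b)=k$ large, and with $v'(\xi)$ very negative for the other $v'\in T$. Then $\nu_{v',b'}=0$, and $w_v-ks_b$, $\nu_{v,b}-k$ and the other $\nu_{v,b'}$ are independent of $k$. The coefficient of $k^{e+1}$ in $D_T=0$ is $s_b^e$ times the leading coefficient of $D_{v,b}$. This is a contradiction. \qed

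{\bf 3. Random points}. The rest of the paper proves theorem \ref{add}. We average (\ref{addid}) over points $\xi$ whose numerator and denominator are products of many primes of similar size. One average bounds the coefficients at large primes by those at small primes. A second one bounds the coefficients at small primes by a small multiple of all the coefficients.

Put $d=[K:\Q]$, $O={\cal O}_K$ and $|z|=\max|z_\sigma|$. Let $Z$ be large, and
$$L=\log Z,\qquad R=L^A,\qquad\varepsilon=R^{-1/4}.$$
The constant $A$ is chosen after all the other constants. We write $X\lesssim X'$, or $X=\widetilde O(X')$, if $|X|\ll L^CX'$ with an exponent $C$ independent of $A$.

We use Mitsui's prime number theorem ([M], see also [K]). It says that the prime elements of $O$ with $|p|\ll Z$, weighted by $\log\N p$, are equidistributed in convex sets and in reduced classes to moduli of norm $\leq L^{A'}$. The error is $O(Z^dL^{-A'})$, for every $A'$. The same holds for the elements $x$ of a fixed ideal $\fa$ such that $x\fa^{-1}$ is prime.

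Let $\f$ be an ideal whose prime factors are those in $T$ and those occurring in $\xi_0$. Take it so divisible that $\xi_0x$ lies in the sector whenever $x\equiv1\bmod\f$. Let $\Lambda$ be the group of $\fl$-units congruent to $1$ modulo $\f$. It is discrete and cocompact in $K_\infty^*$. Normalize the Haar measure $d^*z$ so that $\Lambda$ has covolume one.

Choose a probability density $\omega\in C_c^\infty(K^*_\infty)$ whose image on $K_\infty^*/\Lambda$ is the Haar measure. A {\it block} is a pair $(p,q)$ of prime elements congruent to $1$ modulo $\f$. We draw $p$ and $q$ independently, with weights $\omega(p/Z)\log\N p$ and $\omega(q/c_0Z)\log\N q$. The constant $c_0$ is so large that always $\N p\leq\N q/2$.

For a multiset ${\bf B}$ of blocks put $X=\prod p$ and $Y=\prod q$. Let $G[{\bf B}]$ be the function $G^\flat$ formed with $\xi_0X/Y$ in place of $\xi_0$. These functions lie in a fixed finite-dimensional space. Choose a basis $\psi_i$ of this space, and smooth compactly supported functions $\theta_i$ with $\int\theta_i\psi_j\,d^*z=\delta_{ij}$. Below, $\theta$ is one of the $\theta_i$.

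Our multisets consist of a fixed part $D$ of at most $n$ blocks and of $U$ independent random blocks. The integer $U$ lies between constants $U_0$ and $U_2$ chosen later. For $u\in\Lambda$ put
$$\xi=\xi_0uX/Y,\qquad\ell_b=\xi_0uX-bY.$$
Only $O(1)$ elements $u$ can have $\theta(\xi)\neq0$. They satisfy $v_\fl(u)>0$ if $U_0$ is large. Then $G(\xi)=G[{\bf B}](\xi)$. Also, the sum in (\ref{addid}) runs over the prime powers $\p^k$ exactly dividing $\ell_b$, with $\p\nmid\f\fl$.

We shall often fix $u$ and $j\leq n$ of the random blocks. Put $H=Z^{U-j}$. Let $x$ and $y$ be the products of the remaining $p$'s and $q$'s, and let $H^{-d}f$ and $H^{-d}f'$ be their laws. Then $0\leq f,f'\lesssim1$. Further,
\begin{equation}\label{data}
\ell_b=\alpha x-\beta y,\qquad(\theta\psi_i)(\xi)=W(x/H,y/H).
\end{equation}
Here all conjugates of $\alpha$ and $\beta$ have comparable size, which is $\ll Z^{2n}$. The function $W$ is smooth, with uniformly bounded support and derivatives. Multiplying $\ell_b$ by a fixed integer, we may assume $\alpha,\beta\in O$ in the estimates.

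{\bf 4. Fourier estimates}. Let $\mathbb T$ be the torus dual to $O$. Put
$$\M(P)=\{\gamma\in\mathbb T:\|e\gamma\|\leq P/H\mbox{ for some integer }1\leq e\leq P\}.$$
There is $c=c(d)>0$ such that, for $P\leq H^{1/10}$,
\begin{equation}\label{minor}
\widehat f(\gamma)\lesssim P^{-c}H^d\qquad(\gamma\notin\M(P)).
\end{equation}

To see this, suppose that $|\widehat f(\gamma)|\geq\eta H^d$. Split $x=x_1x_2$ into independent factors of sizes $H_1,H_2\geq H^{1/3}$. With probability $\geq\eta/2$, the characteristic function of $x_2$ has modulus $\geq\eta/2$ at $x_1\gamma$. By the large sieve, such frequencies are covered by $\lesssim\eta^{-2}$ balls of radius $1/H_2$. Take the most popular ball, and then the most popular coset $x_1+\Z$. We find $\gg\delta H_1$ integers $|i|\ll H_1$ with $\|i\gamma\|\ll1/H_2$, where $\delta=\eta^3L^{-C}$. Vinogradov's lemma ([GT], lemma 3.2), applied to each coordinate, gives $\gamma\in\M(O(\delta^{-O_d(1)}))$ when $\delta^{-1}$ is at most a small power of $H$. This proves (\ref{minor}).

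Next we choose a model for $f$. Put $R_1=\exp((\log L)^2)$. Let $f^\sharp(x)$ be the product of two factors:

-- the limiting density of $x/H$, which is a multiplicative convolution power of $\omega$;

-- the indicator, normalized to have mean one, of the $x\equiv1\bmod\f$ with no prime factor of norm $\leq R_1$.

Let $f^B$ be obtained from $f^\sharp$ by truncating inclusion--exclusion at $(\log L)^2$ prime factors, as in Brun's pure sieve. Its moduli are $H^{o(1)}$. Put $h_0=f-f^B$. For every $A'$,
\begin{equation}\label{model}
\|f^\sharp-f^B\|_2^2\ll H^dL^{-A'},\qquad\sup|\widehat h_0|\ll H^dL^{-A'}.
\end{equation}
The first bound follows from the Bonferroni inequalities. For the second, use Mitsui's theorem for each factor of $x$ on $\M(L^{A''})$, with $A''$ large. Outside this set use (\ref{minor}) for $f$, and Poisson summation for $f^B$. Poisson summation also shows that $\widehat{f^B}=O(1)$ outside $\M(H^{1/10})$. Everything said about $f$ applies to $f'$.

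The set $\M(H^{1/10})$ is a disjoint union of neighbourhoods of torsion points, called arcs. For $h\in\ell^2(O)$ let $E_h(\p)$ be $H^{-d}\int|\widehat h|^2$, taken over the arcs whose centre has annihilator divisible by $\p$. An annihilator has $O(L)$ prime factors. So
\begin{equation}\label{energy}
\sum_\p E_h(\p)\lesssim H^{-d}\|h\|_2^2.
\end{equation}

Let $\m$ be an ideal and $\kappa$ a unit modulo $\m$. Let ${\cal C}$ be a set of pairs of classes modulo $\m$ on which $x\equiv\kappa y$. Put
$$r[h,h'](\ell)=\varphi(\m)H^{-2d}\sum_{(x,y)\in{\cal C},\ \alpha x-\beta y=\ell}h(x)h'(y)W(x/H,y/H),$$
where $\varphi$ is Euler's function.

\begin{lemma}\label{line}
Let $\alpha\beta\m=\s_0\s_1$ be a factorization into coprime ideals, of total norm $\leq H^{c/20}$. Suppose that $\|h\|_2^2,\|h'\|_2^2\lesssim H^d$, and that $\widehat h\lesssim H^{d-c/10}$ outside $\M(H^{1/10})$. Then
$$\sum_\ell|r[h,h'](\ell)|\lesssim\N\s_0\cdot H^{-d}\sup|\widehat h|+H^{-c/20}+\sum_{\p|\s_1}E_h(\p)^{1/2}.$$
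The same bound holds for $r[h',h]$.
\end{lemma}

{\bf Proof}. We bound $\sum\Phi(\ell)r(\ell)$ for $|\Phi|\leq1$. Expanding $W$ in a Fourier series, replace it by a product of smooth cutoffs $\chi(x/H)\chi(y/H)$ and additive characters. Split $x$ into classes modulo $\beta\m$, and $y$ into classes modulo $\alpha\m$. For a class $x_0$ put
$$a(x_0)=\frac{\N(\beta\m)}{H^d}\sup_{\gamma\in\mathbb T}\Bigl|\sum_{x\equiv x_0}\chi(x/H)h(x)\gamma(x)\Bigr|.$$
On a pair of classes, $\alpha x$, $\beta y$ and $\ell$ run through cosets of the same lattice $\alpha\beta\m$. Each takes $\ll H^d/\N(\beta\m)$ values. Apply Parseval's identity on this lattice, and then the Cauchy--Schwarz inequality over the pairs of classes with $x\equiv\kappa y$. This bounds our sum by $H^{-d/2}\|h'\|_2$ times the root mean square of $a$.

Write $h=h_1+h_2$, where $\widehat h_1$ is the restriction of $\widehat h$ to the arcs counted by $E_h(\p)$ for some $\p|\s_1$. The contribution of $h_1$ to the root mean square is $\ll H^{-d/2}\|h_1\|_2$. That of $h_2$ is
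$$\ll H^{-d}\sup_\gamma\sum_t|\widehat h_2(\gamma+t)|,$$
where $t$ runs through the points killed by $\beta\m$.

The points $\gamma+t$ outside $\M(H^{1/10})$ contribute $\lesssim H^{-c/20}$. Suppose $\gamma+t$ and $\gamma+t'$ lie in the remaining arcs. Then $t-t'$ equals the difference of the two centres, since the discrepancy has order $\leq H^{1/2}$ and size $\ll H^{-9/10}$. So $t-t'$ is killed by $\s_0$. Hence there are at most $\N\s_0$ such points. \qed

Call a prime $\p$ of norm $>R$ {\it bad of the first kind} if $E_{h_0}(\p)>R^{-1/2}$ for one of the finitely many functions $h_0$ that occur. By (\ref{energy}) there are $\lesssim R^{1/2}$ such primes.

Let $\m$ be prime to $\f\fl$, and let ${\cal C}$ consist of all pairs of units with $x\equiv\kappa y$. Let $\Omega\subset\widehat O^2$ be the set of pairs in ${\cal C}$ which are congruent to $(1,1)$ modulo $\f$ and are units at all primes of norm $\leq R_1$. Let $\rho$ be the density of the image under $\alpha x-\beta y$ of the uniform probability measure on $\Omega$. Let $\rho_\infty$ be the density of the image of $W(x/H,y/H)$ times the limiting archimedean law of $(x,y)$. The Haar measures are normalized so that $K$ has covolume one in the adeles.

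\begin{corollary}\label{equi}
In lemma \ref{line}, suppose that $\N\s_0\ll R^3$. Suppose also that $\s_1$ is a product of $O(1)$ primes of norm $>R$, none of them bad of the first kind. Then
$$\sum_\ell|r[f,f'](\ell)-\rho(\ell)\rho_\infty(\ell)|\lesssim\varepsilon,\qquad\sum_\ell r[f,f'](\ell)=\int\rho_\infty+\widetilde O(\varepsilon).$$
\end{corollary}

{\bf Proof}. By lemma \ref{line} and (\ref{model}) we may replace $f,f'$ by their models. For fixed $\ell$, the linear equation and the congruences define a coset of a rank one $O$-module. Its covolume is at most a small power of $H$. Brun's pure sieve on this coset gives the archimedean integral times the product of the local densities, which is $\rho_\infty(\ell)\rho(\ell)$. The sum of the errors over $\ell$ is $O(L^{-A'})$ for every $A'$. The same sieve in the two variables $x,y$ gives the second formula. \qed

{\bf 5. Large prime divisors}. Put $P_1=Z^{(8dn+4)/c}$. Choose an integer $C_1$ which is large in terms of $d$ and $n$. Put $C_2=C_1+n+3$, and then choose $U_0$ large in terms of $C_2$ and $|S|$. Put
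$$Y_0=Z^{d(U_0+n+1)}.$$
Choose $U_1$ large in terms of $U_0$, and put $U_2=U_1+n+C_1+1$.

For each $b\in S'$ choose a dyadic range of norms of size $\asymp Z^{dC_2}$, the ranges being disjoint. Let ${\cal D}_b$ be the set of primes in this range which are not bad of the first kind, and for which all $E_f$ and $E_{f'}$ are $\leq Z^{-8dn-6}$. By (\ref{energy}), almost every prime of the range belongs to ${\cal D}_b$.

Fix $a\in S'$. For $\fd_b\in{\cal D}_b$, $b\neq a$, put $\fd=\prod\fd_b$. Impose the conditions $\xi\equiv b\bmod\fd_b$ for all $b\neq a$. They amount to a congruence $x\equiv\kappa y\bmod\fd$. Let $\bar r$ be the average over the $\fd_b$ of $r[f,f']$, formed with $\ell_a$ and this congruence.

\begin{lemma}\label{large}
Let $U_0+n+C_1+2\leq U\leq U_2$. Among the primes with
\begin{equation}\label{range}
Z^{d(U-C_1-1)}<\N\p\leq Z^{d(U-C_1)}
\end{equation}
there is an exceptional set with $\sum1/\N\p\ll Z^{-1}$, outside which
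$$\N\p\sum_{\p|\ell}\bar r(\ell)=\sum_\ell\bar r(\ell)+O(Z^{-1})$$
for all $a$ and all data (\ref{data}).
\end{lemma}

{\bf Proof}. Let $f^\circ$ have Fourier transform $\widehat f\cdot1_{\M(P_1)}$, and similarly for $f'$. Let $\bar r^\circ$ be formed from these two functions. Apply lemma \ref{line} to $f-f^\circ$ and $f'-f'^\circ$, with $\s_1=\fd$ and $\N\s_0\ll Z^{4dn}$. By (\ref{minor}),
$$\sum_\ell|\bar r(\ell)-\bar r^\circ(\ell)|\lesssim Z^{-4dn-3}.$$
A nonzero $\ell$ has $O(L)$ prime factors, and there are $O(Z^{4dn})$ data (\ref{data}). Markov's inequality therefore gives an exceptional set of the required size, outside which
$$\N\p\sum_{\p|\ell,\ \ell\neq0}|\bar r(\ell)-\bar r^\circ(\ell)|\leq Z^{-1}$$
for all the data. The term $\ell=0$ is harmless. Indeed $\bar r(0)=0$ and $\bar r^\circ(0)\lesssim P_1^{O(1)}H^{-d}$, while $C_1$ is large.

It remains to treat $\bar r^\circ$. The function $f^\circ(x)f'^\circ(y)$ is a superposition, of total weight $P_1^{O(1)}$, of characters with frequencies $\gamma,\gamma'\in\M(P_1)$. Detect the condition $\p|\ell$ by characters $t$ killed by $\p$. Detect the congruence by characters $t'$ killed by $\fd$. The terms with $t=0$ give $\sum\bar r^\circ$. By Poisson summation, a term with $t\neq0$ is negligible unless both
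$$t\alpha+t'-\gamma\qquad\mbox{and}\qquad t\beta+\kappa t'+\gamma'$$
are within $Z/H$ of zero.

Suppose they are. Choose an integer $1\leq e\leq P_1^2$ with $\|e\gamma\|,\|e\gamma'\|\leq P_1^2/H$. Eliminating $t$ gives
$$\|e(\beta-\kappa\alpha)t'\|\ll P_1^2Z^{2n+1}/H.$$
A nonzero point killed by an ideal $\fa$ has size $\gg\N\fa^{-1/d}$. The element $e(\beta-\kappa\alpha)$ is a unit modulo $\fd$, because $\xi\not\equiv a$ modulo each $\fd_b$. Hence $t'=0$. Then $\|e\alpha t\|\ll P_1^2Z/H$, which forces $t=0$ by (\ref{range}). This is a contradiction. \qed

Call the exceptional primes {\it bad of the second kind}. Their norms exceed $Y_0$. A prime is {\it good} if its norm is $>R$ and it is not bad of either kind. A power $\p^k$ with $\p\nmid\f\fl$ is {\it admissible} in two cases: when $\p$ is good and $k=1$, and when $\N\p\leq R$ and $\N\p^k\leq R^2$. The estimates above give
\begin{equation}\label{inadm}
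\sum_{\p^k\ \rm not\ admissible}\N\p^{-k}\lesssim R^{-1/2},
\end{equation}
where the sum is over $\p\nmid\f\fl$.

{\bf 6. Averages}. Since $G$ has degree $\leq n$, we can write
$$G[{\bf B}]=\sum_{|J|\leq n}\delta G({\bf B}_J).$$
Here ${\bf B}_J$ runs through the subfamilies of ${\bf B}$, and $\delta G({\bf B}_J)$ is the corresponding iterated difference.

Call a block {\it allowed} for $G$ if its two primes are good. For $G=G_{b,\p,k}$ we also require them to differ from $\p$. Define $\widetilde G[{\bf B}]$ by deleting the terms which involve a block that is not allowed. Put
$$\|G\|=\max_{D,\theta}\Bigl|\int\theta\,\delta G(D)\,d^*z\Bigr|,\qquad\mu_{D,\theta}(G)=\E\int\theta\,\widetilde G[{\bf B}]\,d^*z.$$
In the maximum, $D$ runs through the multisets of at most $n$ allowed blocks. In the expectation, ${\bf B}$ consists of $D$ and $U$ random blocks. We have
\begin{equation}\label{recover}
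\|G\|\ll\max_{D,\theta}|\mu_{D,\theta}(G)|.
\end{equation}
Indeed, the iterated difference of $\mu_{D,\theta}(G)$ in $D$ equals $\int\theta\,\delta G(D)$ plus averages of differences of higher order. So (\ref{recover}) follows by descending induction on $|D|$.

For a unit class $\zeta$ modulo $\m$, with $\m$ prime to $\f\fl$ and to $D$, consider the average
\begin{equation}\label{av}
\langle\Phi\rangle=\varphi(\m)\,\E\sum_{u\in\Lambda}\theta(\xi)\,1_{\xi\equiv\zeta\bmod\m}\,\Phi.
\end{equation}
Expand $\widetilde G$ in differences and in the basis $\psi_i$, and fix the blocks involved in each term. When corollary \ref{equi} applies to $\m$, we obtain
\begin{equation}\label{mean}
\langle\widetilde G\rangle=\mu_{D,\theta}(G)+\widetilde O(\varepsilon\|G\|).
\end{equation}
Here the choice of $\omega$ makes the archimedean integrals, summed over $u$, equal to $\int\theta\psi_i\,d^*z$, whichever blocks are fixed. The blocks that meet $\m$ have probability $\lesssim Z^{-d}$.

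Let $\widetilde F$ be the left side of (\ref{addid}), with each $G$ replaced by $\widetilde G$ and the inadmissible prime powers omitted. Then $\widetilde F=0$, unless $XY$ has a bad prime factor or some $\ell_b$ is exactly divisible by an inadmissible power. Call such configurations {\it exceptional}.

\begin{lemma}\label{exc}
Let $D$ consist of blocks of good primes, and let $\N\m\leq Z^{d(U-n)}$. Suppose that at each prime of $\m$ which is not good, $\zeta$ determines the valuation of every $\ell_b$, and this valuation is zero or admissible. Then the absolute value of the measure (\ref{av}) has total mass $\lesssim1$. The exceptional configurations have mass $\lesssim\varepsilon$.
\end{lemma}

{\bf Proof}. Use (\ref{data}) with $j=0$. As $f,f'\lesssim1$, the measure is $\lesssim$ the normalized counting measure on the lattice $x\equiv\kappa y\bmod\m$ in a box of side $O(H)$. Consider one of the forms $x$, $y$, $\ell_b$. Its kernel on this lattice has covolume $\ll H^d$. So the image measure is $\lesssim$ the normalized counting measure on an ideal, in a box with comparable sides. Away from $\f\fl$ this ideal divides $\m$. The form does not take the value zero on our configurations. The nonzero elements that are divisible by a further ideal $\fa$ have mass $\lesssim1/\N\fa$. Now apply (\ref{inadm}). A second factor of a good prime of $\m$ has mass $\lesssim1/R$. \qed

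{\bf 7. Proof of theorem \ref{add}}. Let $M$ be the maximum of $\|G_{b,\p,k}\|$ over all $b$ and all admissible $\p^k$ with $\N\p\leq Y_0$. This is the maximum of a finite set. We show that $M=0$.

{\bf Part A)}. Take $U=U_0$ and $\m=1$. All primes dividing the $\ell_b$ have norm $\leq Y_0$. So $\widetilde G_0\lesssim M$ outside the exceptional configurations. By (\ref{recover}), (\ref{mean}) and lemma \ref{exc},
$$\|G_0\|\lesssim M+\varepsilon\|G_0\|.$$
Since $A$ is large, $\|G_0\|\lesssim M$.

{\bf Part B)}. We claim that
\begin{equation}\label{desc}
\|G_{a,\p,k}\|\lesssim M\qquad\mbox{for all admissible }\p^k\mbox{ with }\N\p\leq Z^{d(U_1+n+1)}.
\end{equation}
Use induction on $U$ in (\ref{range}). The number of steps is bounded independently of $A$ and $Z$.

Let $\p$ be a good prime in the range (\ref{range}). Average against $\theta(\xi)$ with the weight
$$\N\p\cdot1_{\xi\equiv a\bmod\p}\cdot{\rm Avg}_\fd\Bigl(\varphi(\fd)\prod_{b\neq a}1_{\xi\equiv b\bmod\fd_b}\Bigr).$$
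By lemma \ref{large}, and corollary \ref{equi} for the modulus $\fd$, formula (\ref{mean}) holds for this average. Each $\ell_b$ has $O(1)$ prime factors in ${\cal D}_b$. So the weight is $\lesssim\N\p\cdot1_{\xi\equiv a\bmod\p}$, and lemma \ref{exc} applies with $\m=\p$.

On the support of the weight we have
$$\N(\ell_a/\p)\ll Z^{d(C_1+n+1)},\qquad\N(\ell_b/\fd_b)\ll Z^{d(U-C_1-3)}\quad(b\neq a).$$
So every prime in (\ref{addid}) other than $\p$ is covered by the induction hypothesis. Hence $\widetilde G_{a,\p,1}\lesssim M$ outside the exceptional configurations. As in part A), we get $\|G_{a,\p,1}\|\lesssim M$. This proves (\ref{desc}).

{\bf Part C)}. Take $U=U_1$. Fix $a\in S'$, an admissible $\p^k$ with $\N\p\leq Y_0$, a function $\theta$, and a multiset $D$ allowed for $G_{a,\p,k}$. For admissible $\q^i$ put $g(\q^i)=\mu_{D,\theta}(G_{a,\q,i})$. Extend $g$ additively to coprime products. Note that $g(\p_*)=0$.

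Let $\fa_1,\fa_2$ be coprime ideals of norm $\ll Y_0^2$, prime to $D$. Assume that each is a good prime, multiplied by at most one of $\p^k$ and $\p_*$. Assume also that
$$\fa_1=\eta\fa_2,\qquad\eta\in K^*,\quad\eta\equiv1\bmod\f,\quad|\eta-1|\leq\varepsilon.$$
We claim that
\begin{equation}\label{close}
g(\fa_1)-g(\fa_2)\lesssim\varepsilon M.
\end{equation}

Let $\m$ be the product of the $\q^{i+1}$, over the $\q^i$ exactly dividing $\fa_1\fa_2$. Then $\N\m\ll Y_0^8$, so corollary \ref{equi} and lemma \ref{exc} apply by the choice of $U_1$. For $e=1,2$ choose a unit class $\zeta_e$ modulo $\m$ with two properties: the $\m$-part of $\ell_a$ is $\fa_e$, and the other $\ell_b$ are prime to $\m$. Such classes exist by the choice of $T$.

By lemma \ref{exc} and parts A) and B), the two averages satisfy $\langle\widetilde F\rangle_e\lesssim\varepsilon M$. We compare them term by term.

1) By (\ref{mean}), the two averages of $\widetilde G_0$ differ by $\widetilde O(\varepsilon M)$.

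2) The primes dividing $\fa_e$ contribute $g(\fa_e)+\widetilde O(\varepsilon M)$.

3) Consider the sum over the primes dividing $\ell_b$, where $b\neq a$. Expand it in differences and in the basis $\psi_i$, and fix the blocks involved. We get a function of $\ell_b$ alone, of size $\lesssim M$. For both classes, $\ell_b$ is a uniformly distributed unit at each prime of $\m$. So the densities $\rho$ coincide. By corollary \ref{equi} the two averages differ by $\widetilde O(\varepsilon M)$.

4) In the same way, the remaining primes dividing $\ell_a$ give a function of the ideal $\ell_a\fa_e^{-1}$. This function is the same for $e=1,2$. The set $\Omega$ is stable under multiplication by units of $\widehat O$ congruent to $1$ modulo $\f$. Hence the two densities satisfy $\rho_1(\eta\ell)=\N\eta\cdot\rho_2(\ell)$. After rescaling, $\rho_\infty$ has uniformly bounded support and derivatives. Also, $\rho_e$ has mean $\lesssim1$ on the relevant box. So the substitution $\ell\mapsto\eta\ell$ shows that these averages too differ by $\widetilde O(\varepsilon M)$.

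This proves (\ref{close}).

Let $\q$ be a good prime with $Y_0<\N\q\ll Y_0^2$. If $\N\q\ll Y_0$, Mitsui's theorem provides a good prime $\q'$ such that (\ref{close}) applies to the pair $\p^k\q,\ \q'$. If $\N\q>2\N\p_*\cdot Y_0$, it provides one for the pair $\q,\ \p_*\q'$. Indeed, the candidates form a proportion $\gg\varepsilon^d$ of the primes of their size, and the bad primes form a proportion $\lesssim Z^{-1/2}$.

Start with a good prime $\q_0$ of norm in $(Y_0,2\N\p_*\cdot Y_0]$. Make one step of the first type. Then make $O(L)$ steps of the second type, until the norm returns to this interval. We reach a good prime $\q_1$ with
$$g(\q_1)-g(\q_0)=g(\p^k)+\widetilde O(\varepsilon M).$$
Repeat this indefinitely. The values $g(\q_i)$ stay bounded, so $g(\p^k)\lesssim\varepsilon M$.

By (\ref{recover}) we conclude that $M\lesssim\varepsilon M$. For large $A$ and $Z$ this forces $M=0$. Then $\|G_0\|=0$ by part A). Any given $\p^k$ with $\p\nmid\f\fl$ is admissible when $Z$ is large. Taking $D$ empty gives $G_0^\flat=0$ and $G^\flat_{b,\p,k}=0$. This proves theorem \ref{add}, and with it theorems \ref{main}, \ref{A} and \ref{B}. \qed

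\end{document}
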